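\documentclass[a4paper,11pt]{amsart}
\usepackage{amsmath,amssymb}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newcommand{\R}{\mathbb R}
\newcommand{\cE}{\mathcal E}
\newcommand{\cF}{\mathcal F}
\newcommand{\cG}{\mathcal G}
\newcommand{\cH}{\mathcal H}
\newcommand{\cM}{\mathcal M}
\newcommand{\cO}{\mathcal O}
\newcommand{\db}{\bar\partial}
\newcommand{\eps}{\varepsilon}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\Ext}{Ext}

\title[Bundles with large discriminant on non-K\"ahler surfaces]
{Holomorphic vector bundles with large discriminant on non-K\"ahler surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove the irreducibility theorem of Gieseker--Li and O'Grady for all
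non-K\"ahler surfaces of algebraic dimension zero, in every rank and for every
Gauduchon metric. On any non-K\"ahler surface, torsion-free sheaves of large
discriminant are classified up to deformation by rank, determinant and $c_2$.
The main step holds on every compact complex surface and for every compact simple
group: an instanton moduli space of large charge has no compact component.
\end{abstract}

\maketitle

\section{Motivation}

A stable rigid bundle is a point component of a moduli space. K\"uhnel \cite{Ku}
studied such bundles in rank $2$ on non-K\"ahler surfaces, where their
discriminant
$$\Delta=\frac1r\Big(c_2-\frac{r-1}{2r}c_1^2\Big)$$
must vanish. He was motivated in part by the problem of describing the moduli
spaces themselves, and what stopped him on class VII surfaces was the absence of
a method for non-filtrable bundles. The same difficulty appears in Teleman's work
\cite{Te}: there might be whole components which no construction by extensions
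can reach.

On a projective surface this does not happen for large $\Delta$. The moduli space
is then irreducible, by Gieseker--Li \cite{GL} and O'Grady \cite{OG}. Their proofs
use restriction to curves of high degree to show that every component meets the
boundary. A surface with algebraic dimension $a(X)=0$ has only finitely many
curves, and an Inoue surface has none. In this article the curves are replaced by
a maximum principle for the curvature density.

\section{Results}

Let $\cM^{st}_{r,\delta,c_2}$ be the moduli space of stable bundles with rank
$r\ge2$, determinant $\delta$ and second Chern class $c_2$. Following \cite{BL},
a torsion-free sheaf is \emph{irreducible} if it has no non-zero subsheaf of
smaller rank.

\begin{thm}\label{irr}
Let $X$ be a non-K\"ahler compact complex surface with $a(X)=0$. There is
$\Delta_0=\Delta_0(X,r)$ such that, for $\Delta\ge\Delta_0$ and every Gauduchon
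metric, $\cM^{st}_{r,\delta,c_2}$ is non-empty and irreducible. It is a normal
local complete intersection of dimension $2r^2\Delta$, and the irreducible
bundles are dense in it.
\end{thm}

The surfaces in question are the Inoue surfaces, the non-elliptic Hopf surfaces,
the minimal class VII surfaces with $b_2>0$, and all their blowups.

\begin{cor}\label{filt}
On these surfaces every holomorphic bundle of rank $r$ with $\Delta\ge\Delta_0$
can be deformed, through vector bundles, to a filtrable one.
\end{cor}

Call two torsion-free sheaves \emph{equivalent} if they are joined by a chain of
flat families of torsion-free sheaves, with connected bases and constant
determinant.

\begin{thm}\label{equiv}
Let $X$ be any non-K\"ahler compact complex surface. Two torsion-free sheaves
with the same rank $r\ge2$, determinant and $c_2$ are equivalent, provided that
$\Delta$ exceeds a bound depending on $X$ and $r$.
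\end{thm}

Both theorems rest on the next one. An \emph{instanton} is an anti-self-dual
connection, and its \emph{energy} is $\int|F|^2$. Reducible and obstructed
instantons are included in the moduli spaces.

\begin{thm}\label{comp}
Let $X$ be a compact complex surface with a Hermitian metric, and $G$ a compact
simple Lie group. There is $k_0$ such that no moduli space of $G$-instantons of
energy $k\ge k_0$ on $X$ has a compact connected component.
\end{thm}

We comment on the scope and on earlier work. The bounds $\Delta_0$ and $k_0$ are
not effective, and nothing is claimed about small discriminant. For elliptic
surfaces there are descriptions by spectral curves \cite{BH,BM}; they give
connectedness in rank $2$ on the classical Hopf surface \cite{BG}. On class VII
surfaces with small $b_2$, certain rank $2$ moduli spaces of small discriminant
were determined in \cite{Sch,Te}. We know of no earlier irreducibility theorem
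for large $\Delta$ on the surfaces of Theorem \ref{irr}. The recent proof of the
global spherical shell conjecture \cite{OA} is not used.

The plan of reaching the boundary and then merging components is that of
\cite{GL,OG}. The merging step is a version of Taubes' stabilisation theorem
\cite{T2}, proved here with his norms. Averaging a second variation over the
quaternions goes back to work on Yang--Mills stability, see \cite{T1}. The
exponent $3/4$ in Lemma \ref{index} arises as in Cheeger--Tian \cite{CT}.

\section{Introduction}

Anti-self-duality is conformally invariant, so we assume that the fundamental
form satisfies $\partial\db\omega=0$. Put $\Box=2i\Lambda\partial\db$, which is
$\sum\partial_\mu^2$ on $\R^4$. We write $|x-y|$ for the distance and
$\|\cdot\|_q$ for $L^q$ norms. Constants implied by $\lesssim$, as well as
$c,C>0$, do not depend on the connection or its energy. Uhlenbeck's theorems are
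used freely \cite{DK}, and $\eps_0$ is the threshold of $\eps$-regularity.

Let $A$ be a connection on a Euclidean bundle $V$ of bounded rank. Identify
$a\in\Omega^1(V)$ with its $(0,1)$-part $\alpha$, and let $I$ be multiplication
of $\alpha$ by $i$. The complex linear operator
$$D\alpha=\sqrt2\,(-i\Lambda\partial_A\alpha,\ \db_A\alpha)$$
has kernel $\{a: d_A^+a=d_A^+Ia=0\}$. It differs from $(d_A^*,\sqrt2d_A^+)$ by a
term of order zero which does not depend on $A$.

\subsection*{Uniform estimates}
Suppose $|F^+|\lesssim1$, and let $L$ be $DD^*$ or $L_+=2d_A^+d_A^{+*}$. Then
$L=\nabla^*\nabla+O(1)$ for a metric connection $\nabla$, because $F^-$ does not
enter the Weitzenb\"ock formula. By Kato's inequality the kernel of $e^{-tL}$ is
dominated by $e^{Ct}$ times the scalar heat kernel. Hence $L$ has at most $m$
eigenvalues in $[0,3]$, where $m$ is independent of $A$.

Choose $t_0\in[1,2]$ such that $(t_0,t_0+c)$ contains no eigenvalue. We call a
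section \emph{low} if it lies in the spectral subspace of $[0,t_0]$. Let $\cG$ be
zero on the low sections and $L^{-1}$ on their complement. The heat kernel bound
gives the following.
\begin{itemize}
\item A low section satisfies
$\|w\|_\infty+\|\nabla w\|_2+\|\nabla^*\nabla w\|_\infty\lesssim\|w\|_2$.
\item The kernel of $\cG$ is $O(|x-y|^{-2})$.
\item The operator $(L+C)^{-2}:L^2\to L^\infty$ is uniformly bounded.
\end{itemize}
The function $|x-y|^{-2}$ just fails to be square integrable. The next lemma
removes the resulting logarithm.

\begin{lemma}\label{sup}
Let $B$ be a fixed smooth map between the form bundles on which $D$ acts. Then
$\|\cG(Ba)\|_\infty\lesssim\|a\|_2+\|Da\|_2$.
\end{lemma}

\begin{proof}
By the last item we may replace $\cG$ by $(L+C)^{-1}$, with $C$ so large that the
potential of $L+C$ is at least $1$. Let $g$ be a Green section of $L+C$ with a
unit pole at $x$. Let $\gamma$ be the scalar Green function of $d^*d+1$, and put
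$v=g/\gamma$. Kato's inequality gives $|v|\le1$, and off the pole
$$(d^*d+1)(\gamma|v|^2)\le-2\gamma|\nabla v|^2 .$$
Integration yields $\int\gamma|\nabla v|^2\le1/2$.

Let $s$ be the distance from $x$, $\xi=s\,ds$, and let $\sigma$ be the symbol of
$D$. Since $\operatorname{div}(\gamma\xi)=2\gamma+O(1/s)$, the Clifford relations
give
$$D^*\big(\gamma\,\sigma(\xi)B^*v\big)=-2B^*g+O\big((|v|+|\nabla v|)/s\big).$$
Both $\gamma\sigma(\xi)B^*v$ and the error term are bounded in $L^2$. Now pair
with $a$.
\end{proof}

Let $A$ be an instanton. On $X$, let $P$ be the spectral projection of $D^*D$ for
$[0,t_0]$. On $\R^4$, let $P$ be the projection onto the $L^2$ kernel of $D$.
Define a measure $p$ by $\int\chi\,dp=\Tr(\chi P)$, and put
$\rho_V=|F_V|^2\,\mathrm{vol}$.

\begin{lemma}\label{index}
There is a universal $\kappa>0$ with the following property. If $\chi$ is
supported in $B(y,s)$, where $s\le1$ in the case of $X$, and
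$|\chi|+s|d\chi|\lesssim1$, then
$$\Big|\int\chi\,dp-\kappa\int\chi\,d\rho_V\Big|
\lesssim\big(1+\rho_V(B(y,2s))\big)^{3/4}.$$
\end{lemma}

\begin{proof}
Put $h(t)=\Tr(\chi e^{-tD^*D})-\Tr(\chi e^{-tL})$ with $L=DD^*$. Then
$$h'(t)=-\Tr([D,\chi]D^*e^{-tL})=\int\la d\chi,j_t\ra ,$$
where $j_t$ is a contraction of the kernel of $D^*e^{-tL}$ on the diagonal. Let
$h^0$, $j^0_t$ belong to the trivial connection. Let $\ell=\ell(x)\le s$ be
maximal with $\rho_V(B(x,\ell))\le\eps_0$. On $B(x,\ell/2)$ the connection is
bounded with all derivatives at scale $\ell$.

For $t\ge\ell^2$ (and $t\le1$ on $X$), the heat kernel bound and interior
parabolic estimates give $|j_t|+|j_t^0|\lesssim\ell^{-1}t^{-2}$. For $t\le\ell^2$
we use the heat expansion $j_t\sim\sum t^{(i-5)/2}u_i$, in which $u_i$ is a local
invariant of weight $i$. Curvature has weight $2$ and trace zero, so
$u_0,\dots,u_3$ do not depend on $A$. The remainder is uniform at scale $\ell$ by
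the Gaussian bound. Thus $|j_t-j_t^0|\lesssim\ell^{-4}t^{-1/2}$. Altogether
$\int|j_t-j^0_t|\,dt\lesssim\ell^{-3}$.

The same count of weights shows $h(t)-h^0(t)\to\kappa\int\chi\,d\rho_V$ as
$t\to0$, and $\kappa>0$ by the index theorem. On $X$ we have
$h(1)-h^0(1)=\int\chi\,dp+O(1)$, since $D^*D$ and $L$ have the same non-zero
spectrum. On $\R^4$ let $t\to\infty$ instead.

So the error is $O(1+s^{-1}\int_{B(y,s)}\ell^{-3})$. By Vitali's lemma,
$\{\ell<\tau\}\cap B(y,s)$ has volume
$\lesssim\min(s^4,\tau^4\rho_V(B(y,2s)))$ for $\tau\le s$. This gives the claim.
\end{proof}

\begin{lemma}\label{neck}
Consider annuli $a_n\le|x|\le b_n$ with $b_n\to0$ and $b_n/a_n\to\infty$. Suppose
that for some $0<\beta\le1$, in some gauge,
$$|x||A_n|+|x|^2|\nabla A_n|\lesssim h:=(a_n/|x|)^\beta+(|x|/b_n)^\beta .$$
If $|s_n|+|\nabla^*\nabla s_n|\lesssim1$, then the means of $s_n$ over the
spheres of radii $Ta_n$ and $b_n/T$ differ by $O(T^{-\beta})$.
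\end{lemma}

\begin{proof}
Interior estimates give $|\nabla s_n|\lesssim1/|x|$. So the mean $f$, as a
function of $\log|x|$, satisfies $f'=O(1)$ and $f''+2f'=O(h)$. Integrate twice.
\end{proof}

\subsection*{Variation of the density}
Now let $V$ be a bundle of compact Lie algebras, and let $\tr$ denote minus the
invariant inner product. Put
$$\rho=\tr(F\wedge F),\qquad f_U(A)=\int U\rho .$$
For an instanton $\rho=|F|^2\mathrm{vol}$. The first two derivatives of $f_U$
along $A+ta$ are
\begin{equation}\label{var}
f_U'(a)=-2\int dU\wedge\tr(F\wedge a),\qquad
f_U''(a)=-2\int dU\wedge\tr(a\wedge d_Aa).
\end{equation}
At an instanton the gradient of $f_U$ is $\pm2\iota_{\nabla U}F$, and
$|d_A^+\iota_{\nabla U}F|\lesssim|\nabla^2U||F|$. If $\db_A\alpha=0$, one more
integration by parts gives
\begin{equation}\label{levi}
f_U''(a)+f_U''(Ia)=-8\int\partial\db U\wedge\tr(\alpha\wedge\bar\alpha)
=2\la Sa,a\ra .
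\end{equation}
Here $S$ is a Hermitian endomorphism of $\Lambda^{0,1}$ with
$|S|\lesssim|\nabla^2U|$, and its scalar part is $\frac12\Box U$. For
$w\in\Omega^+(V)$ we write
$$T_w(a)=\int\la w,[a\wedge a]\ra .$$

\section{Instantons on $\R^4$}

For an instanton on $\R^4$, let $\cH(V)$ be the space of $a\in L^2$ with
$d_A^*a=d_A^+a=0$. It is preserved by the three complex structures $I_1,I_2,I_3$.
We write $\cH$ if $V$ is the adjoint bundle of the simple group $G$.

Fix a smooth radial function $u$ which is $1$ for $|x|\le1$, is $0$ for
$|x|\ge2$, and decreases strictly in between. We also require $\Box u>0$ for
$3/2<|x|<2$.

\begin{lemma}\label{flat}
Let $A$ be a non-flat $G$-instanton on $\R^4$ whose energy in balls grows at most
polynomially.
\begin{enumerate}
\item Let $V$ be a non-flat parallel subbundle of the adjoint bundle. Then
$\cH(V)\ne0$, and $\dim\cH(V)=\infty$ if $V$ has infinite energy.
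\item Let $w\in\Omega^+$ be bounded and non-zero, with $\nabla^*\nabla w=0$.
Assume that $w$ is parallel or that $A$ has finite energy. Then $T_w$ takes a
positive value on $\cH$.
\item Let $w$ be bounded and measurable. If $f_u''+T_w$ has finite positive index
on $\cH$, then $f_u'$ does not vanish on $\cH$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) For finite energy this is the index theorem for the Dirac operator on $S^4$,
whose zero modes are square integrable on $\R^4$. Otherwise there are radii
$s\to\infty$ with $\rho_V(B_{4s})\le C\rho_V(B_s)$, and Lemma \ref{index} gives
$p(\R^4)=\infty$.

(2) Let $s_1,s_2,s_3$ be the components of $w$, say with $s=s_1\ne0$. Up to a
constant factor, $T_w(a)=\sum\la I_i[s_i,a],a\ra$. The sum of the values at
$a,I_1a,I_2a,I_3a$ is zero, so it suffices to show $T_w\ne0$ on $\cH$. If $T_w$
vanishes, so does $T_w(a)+T_w(I_1a)$. This means that $[s,\cH]$ is orthogonal to
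$\cH$.

Suppose $s$ is parallel. The image $V$ of $\ad s$ generates the simple Lie
algebra, so it is not flat. But $\ad s$ is invertible on $\cH(V)\ne0$, a
contradiction.

Suppose $s$ is not parallel. Then the energy is finite, and $A=O(|x|^{-3})$ in a
gauge at infinity. Hence $\nabla s=O(|x|^{-3}\log|x|)$. So $\nabla s$ lies in
$\cH$, as does the contraction $\iota_xF$ with the Euler field. Multiplying
$\nabla^*\nabla s=0$ by $\nabla_xs$ and integrating gives
$|\la[s,\iota_xF],\nabla s\ra|=\|\nabla s\|_2^2\ne0$, again a contradiction.

(3) By \eqref{levi}, the sum of the values of $f_u''+T_w$ at $a,I_1a,I_2a,I_3a$
is $2\int\Box u\,|a|^2$. So this form has finite positive index too. By elliptic
estimates and Rellich's lemma, for any $\eps>0$ the inequality
$\|a\|_{L^2(B_{1.6})}\le\eps\|a\|_{L^2(B_{1.9})}$ holds on a subspace of finite
codimension in $\cH$. For small $\eps$ the form is positive definite there, by
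unique continuation. Therefore $\dim\cH<\infty$, and the energy is finite by (1).
Then $\iota_xF\in\cH$, and $f_u'(\iota_xF)=-\int(x\cdot\nabla u)|F|^2>0$.
\end{proof}

\section{Evenly spread instantons on Hermitian surfaces}

For an instanton of large energy $k$ put
$$R=k^{-1/4},\qquad \rho_R(x)=R^{-4}\rho(B(x,R)),\qquad\Theta=\|\rho_R\|_2^2 .$$
Always $\Theta\gtrsim k^2$. This section proves that the opposite inequality
holds somewhere on each compact component.

\begin{prop}\label{spread}
Every compact connected component $Y$ of the moduli space contains an instanton
with $\Theta\lesssim k^2$.
\end{prop}

\begin{proof}
\emph{Step 1: removing parallel sections.}
Choose a point of $Y$ at which the space $\mathfrak s$ of parallel sections of
the adjoint bundle has maximal dimension. This connection reduces to the
centraliser $H$ of $\mathfrak s$. Its component $Y'$ in the moduli space of
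$H$-instantons maps to $Y$. So $Y'$ has bounded curvature and is compact.

Let $V$ be the bundle associated with $[\mathfrak h,\mathfrak h]$. By maximality,
$V$ has no non-zero parallel section at any point of $Y'$. The central part of
the curvature is a harmonic form with flat coefficients, so its density is $O(k)$
pointwise. There are only finitely many conjugacy classes of semisimple
subalgebras. We may therefore replace $\rho$ by $\rho_V$, which has mass $O(k)$,
and deform only in the directions of $V$.

\emph{Step 2: the functional.}
Embed $X$ isometrically in a Euclidean space, and let $q(x,y)$ be the squared
Euclidean distance. The kernel $\Gamma=(q+R^2)^{-1}$ is a superposition of
Gaussians, hence positive definite. Let $A$ maximise
$$\Phi=-\tfrac12\iint\Gamma\,\rho\,\rho$$
on $Y'$. We may assume $\Theta\ge k^2$ at $A$. Put
$$U(x)=-\int\Gamma(x,y)\,d\rho(y),\qquad
g_j(x)=\int(|x-y|+R)^{-j}d\rho(y).$$
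From $|\nabla q|^2\le4q$ and $\Box q=8+O(\sqrt q)$ we obtain
\begin{equation}\label{U}
|\nabla U|\lesssim g_3,\qquad|\nabla^2U|\lesssim g_4\le g_3/R,\qquad
\Box U\ge8R^2\int\Gamma^3d\rho-Cg_3 .
\end{equation}

Lemma \ref{index} gives $p(X)\lesssim k$ and $\|p_R\|_2\lesssim\Theta^{1/2}$,
where $p_R$ is defined like $\rho_R$. The Hardy--Littlewood--Sobolev inequality
gives $\|g_3\|_4\lesssim\Theta^{1/2}$. Since $g_3$ varies by a bounded factor on
balls of radius $R$, the Cauchy--Schwarz inequality yields
\begin{equation}\label{g}
\int g_3^2\,d(\rho+p)\lesssim\Theta^{3/2},\qquad
\sup g_4\lesssim k^{1/2}\Theta^{1/2}.
\end{equation}

Call a quantity \emph{small} if it is $O(k^{1/2}\Theta^{3/4})$. Thus $k^2$,
$\sup g_4$ and $\int g_3\,dp$ are small. We shall show that $\Theta$ is small,
which is the assertion.

For fixed $j\ge2$ the integral $R^{-4}\int\rho(B(y,jR))\,d\rho(y)$ is comparable
to $\Theta$. Apply Lemma \ref{index} to bump functions which equal $1$ on
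$B(y,2R)$, and integrate against $R^{-4}d\rho(y)$. By H\"older's inequality the
error is $O(R^{-4}k+R^{-4}(R^4\Theta)^{3/4}k^{1/4})$, which is small. So
\eqref{U} implies
\begin{equation}\label{lower}
\int\Box U\,dp\ge c\,\Theta-\text{small}.
\end{equation}

\emph{Step 3: the Levi form.}
Kuranishi's method gives a holomorphic map $\alpha(z)=z+O(|z|^2)$ on a ball in
$\ker D$. The operator $\db_A+\alpha(z)$ is integrable on an analytic subset
defined by at most $m$ equations. Let $Z$ be an irreducible component of this
subset at $0$.

The operator $Ms=\Lambda d_AId_As$ on $\Omega^0(V)$ has index zero. The Gauduchon
condition gives $|\la Ms,s\ra|=\|\nabla s\|_2^2$, so $M$ is invertible. By the
implicit function theorem there are complex gauge transformations $\exp(is(z))$,
with $s(z)=O(|z|^2)$, which achieve $\Lambda F=0$. We obtain a smooth family
$A(z)$ which lies in $Y'$ for $z\in Z$.

Let $h$ be holomorphic, not identically zero on $Z$, and zero on its singular
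locus. For $0<\eps'\ll\eps$, the function $\Phi-\eps|z|^2+\eps'\log|h|$ has a
local maximum at a smooth point of $Z$ near $0$. There the Levi form of $\Phi$ is
at most $\eps$ on the tangent space of $Z$. In the limit, the Levi form of $\Phi$
at $0$ is non-positive on a subspace of bounded codimension in $\ker D$.

We compute this form. Define $w\in\Omega^0(V)$ by requiring
$f_U'(Id_As)=\la w,Ms\ra$ for all $s$. Taking $s=w$ and using \eqref{g}, we get
\begin{equation}\label{w}
\|\nabla w\|_2\lesssim\Theta^{3/4}.
\end{equation}
No bound on $w$ itself is available near reducible connections, and none will be
used.

On the complex line through $a\in\ker D$, the Laplacian of $A(z)$ at $0$ has the
form $Id_As$. The equation $\Lambda F=0$ gives $Ms=-2\Lambda[a\wedge a]$. By
\eqref{levi}, the Laplacian of $\Phi$ on this line is $2\la(S+W-N)a,a\ra$. Here
$W$ is a constant multiple of $I\ad w$, and
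$$2\la Na,a\ra=\sum_{b=a,Ia}\iint\Gamma\,\dot\rho_b\,\dot\rho_b,\qquad
\dot\rho_b=2\,d\tr(F\wedge b).$$
The operator $N$ is non-negative with a smooth kernel. Its trace is
$O(R^{-4}\rho(X))=O(k^2)$, which is small. We conclude that
$$Q=P(S+W-N)P$$
has a bounded number of positive eigenvalues.

\emph{Step 4: approximate quaternionic symmetry.}
Choose finitely many self-dual forms orthogonal to $\omega$ whose skew
endomorphisms $J_\nu$ of $\Lambda^1$ satisfy $\sum J_\nu^*J_\nu=1$. Each
$J=J_\nu$ anticommutes with $W$ and with the trace-free part of $S$. Hence
\begin{equation}\label{anti}
(S+W)J+J(S+W)=(\Box U)J .
\end{equation}
Moreover $DJ=J'D+B$ for fixed bundle maps $J'$ and $B$. Below, $\|\cdot\|_{HS}$
and $\|\cdot\|_{tr}$ are the Hilbert--Schmidt and trace norms over $\R$.

For $a$ in the range of $P$ we have $(1-P)Ja=D^*\psi_a$, where $\psi_a=\cG DJa$.
Since $Da$ is low, Lemma \ref{sup} gives $\|\psi_a\|_\infty\lesssim\|a\|_2$.
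Therefore, for an orthonormal basis $(a_i)$ of the range of $P$,
\begin{equation}\label{psi}
\sum_i|\psi_{a_i}(x)|^2\lesssim1\qquad\text{for every }x.
\end{equation}
It follows that
$\|(1-P)JP\|_{HS}^2=\sum\la DJa_i,\psi_{a_i}\ra\lesssim k^{1/2}$. By \eqref{U}
and \eqref{g} we also have $\|g_4P\|_{HS}\lesssim k^{1/4}\Theta^{3/4}$. So
\begin{equation}\label{Serr}
\|g_4P\|_{HS}\,\|(1-P)JP\|_{HS}\quad\text{is small.}
\end{equation}
In particular $\|PS(1-P)JP\|_{tr}$ is small.

We claim that $\|PW(1-P)JP\|_{tr}$ is small as well. The operator $W$ also acts
on the target of $D$, and $|[D,W]|\lesssim|\nabla w|$ because $D$ is complex
linear. For $a,b$ in the range of $P$,
$$\la b,WD^*\psi_a\ra=\la[D,W]b,\psi_a\ra+\la WDb,\psi_a\ra .$$
By \eqref{psi}, the first term has trace norm
$O(\|P\|_{HS}\|\nabla w\|_2)$. This is small by \eqref{w}.

The second term has rank at most $m$. To bound its norm, let $v$ be a low
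eigensection with eigenvalue $t$, and put $\psi'=(L-t)^{-1}\psi_a$. The spectral
gap gives $\|\psi'\|_\infty+\|D^*\psi'\|_2\lesssim\|a\|_2$. Hence
$$\la Wv,\psi_a\ra=\la[D^*,W]v,D^*\psi'\ra+\la[D,W]D^*v,\psi'\ra
=O(\|\nabla w\|_2\|v\|_2\|a\|_2).$$
This proves the claim.

Finally, let $\Pi\le P$ be the projection onto the non-positive eigenspaces of
$Q$, and put $\hat J=\Pi J\Pi$. Then
$$\Tr\big(\hat J^*(Q\hat J+\hat JQ)\big)\le0 .$$
By \eqref{anti} and the estimates just proved, $Q\hat J+\hat JQ$ equals
$\Pi(\Box U)J\Pi$ up to an operator of small trace norm. Since $P-\Pi$ has
bounded rank and $\sup|\Box U|$ is small, we may replace $\Pi$ by $P$. By
\eqref{Serr} we may then drop the middle factor $P$ in $\Tr(PJ^*P(\Box U)JP)$.
Summing over $\nu$ gives $\int\Box U\,dp\le\text{small}$. By \eqref{lower},
$\Theta$ is small.
\end{proof}

\section{Compact components on Hermitian surfaces}

To prove Theorem \ref{comp} we shall shrink an instanton where its curvature is
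largest. An almost harmonic self-dual form could obstruct this. The next
proposition shows that, at an evenly spread instanton, such a form has a
quadratic term of large rank.

Limits of rescaled instantons are taken smoothly off a discrete set, after
passing to a subsequence. Self-dual forms are rescaled so as to keep their
pointwise norm.

\begin{prop}\label{rank}
Let $A_n$ be instantons with $k\to\infty$ and $\Theta\lesssim k^2$. Let $w_n$ be
low for $L_+$, with $\|w_n\|_2=1$ and $\|d_{A_n}w_n\|_2\to0$. Let $x_n\in X$ and
$j\ge1$. Then there are $j$ sequences of points, at distances bounded below from
each other and from $x_n$, with the following property. Around each of them, at
scales tending to zero, $(A_n,w_n)$ converges to a pair as in
Lemma \ref{flat}(2).
\end{prop}

\begin{proof}
By Kato's inequality we may assume that $|w_n|$ converges in $L^2$. We first show
that the limit is positive almost everywhere. Write
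$w_n=s\omega+\varphi+\bar\varphi$ with $\varphi$ of type $(2,0)$. Then
$$\db_A\varphi+\partial_A(s\omega)\to0\quad\text{in }L^2 .$$
Wedge this with $\db_As$ and integrate. Using $\db_A^2=0$ and
$\partial\db\omega=0$, we find $\|\nabla s\|_2\to0$. So $|s|$ tends to a
constant, and we are done if this constant is positive.

Otherwise $\|\db_A\varphi\|_2\to0$. A holomorphic section of a bundle with
bounded mean curvature satisfies $\Box\log(|\varphi|^2+\eps)\ge-C$. For our
$\varphi$ and fixed $\eps$, the same computation holds against a test function,
with an error $O(\|\db_A\varphi\|_2)$ after one integration by parts. So the
inequality holds for $\lim|\varphi|$. Hence $\log\lim|\varphi|$ is
quasi-subharmonic. It is not identically $-\infty$, so it is finite almost
everywhere.

We have $\int\rho_R\gtrsim k$ and $\int\rho_R^2\lesssim k^2$. Therefore
$\rho(B(y,R))\ge c$ on a set of volume at least $c$. By the maximal inequality
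and the preceding paragraph, there is a subset of volume at least $c/2$ on which,
in addition,
$$\rho(B(y,t))\le Ckt^4,\qquad\int_{B(y,t)}|\nabla w_n|^2\le Ct^4
\qquad\text{for all }t,$$
and the mean of $|w_n|$ over $B(y,R)$ is bounded below. Choose the $j$ points in
this subset and rescale by $R$. The limit has polynomial energy growth, and $w_n$
converges to a non-zero parallel form. If the limit is not flat we are done.

If it is flat, a finite non-zero amount of energy concentrates at a point. Follow
the bubble tree at this point to its first non-flat vertex. Curvature decays
along the necks \cite[\S7.3]{DK}, so in a radial gauge Lemma \ref{neck} applies
to them. A bounded harmonic form on a flat vertex is parallel. By induction along
the chain of vertices, $w_n$ converges on the first non-flat bubble to a non-zero
bounded harmonic form. This bubble has finite energy.
\end{proof}

\begin{proof}[Proof of Theorem \ref{comp}]
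Suppose there are compact components $Y$ with $k\to\infty$. We omit the index of
the sequence.

\emph{Step 1: an extremal instanton.}
The function
$$\Phi_0=k^{-1}\iint u(|x-y|/R)\,\rho\,\rho$$
is comparable to $\Theta/k^2$. Put $f(A,x,\lambda)=\int u(|x-y|/\lambda)\rho(y)$.
Minimise $\lambda+R\Phi_0(A)$ over all $A\in Y$, $x\in X$ and $\lambda>0$ with
$f\ge\eps_0$. The minimum exists because $Y$ is compact.

Every instanton has a ball of radius $CR$ with energy at least $\eps_0$. By
Proposition \ref{spread} the minimum is therefore $O(R)$. So the minimiser
$(A,x,\lambda)$ satisfies $\lambda\lesssim R$ and $\Theta\lesssim k^2$. Every
ball of radius $\lambda$ has energy at most $\eps_0$, so
$|F|\lesssim\lambda^{-2}$ on $X$.

Rescaling by $\lambda$ at $x$ gives a smooth non-flat limit $A_\infty$ with
bounded curvature. In particular $\lambda\partial_\lambda f$ has a positive limit
$1/c_0$. Keeping $x$ fixed, the equation $f=\eps_0$ defines $\lambda$ as a smooth
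function of the connection. The function $\Psi=\lambda+R\Phi_0$ has a local
minimum at $A$ on $\{F^+=0\}$.

We record its derivatives. Put
$\|a\|_\lambda=\|a\|_2+\lambda\|d_Aa\|_2$. We have
$\lambda'=-(c_0+o(1))\lambda f'$, and on $\ker f'$ the same relation holds for
the second derivatives. The gradient $\eta_1$ of $\lambda$ is supported in
$B(x,2\lambda)$, with $\|\eta_1\|_2\lesssim1$ and
$|d_A^+\eta_1|\lesssim\lambda^{-3}$.

Since $\Phi_0\lesssim1$, balls of radius $2R$ have energy $O(k^{1/2})$. By
\eqref{var}, the gradient $\eta_2$ of $R\Phi_0$ satisfies
$\|\eta_2\|_2\lesssim R$ and $|d_A^+\eta_2|\lesssim R\lambda^{-2}$. Also
$$R\Phi_0''(a)=o(\lambda^{-1})\|a\|_\lambda^2 .$$

\emph{Step 2: multipliers.}
There is a pair $(t,w)\ne0$, with $t\ge0$ and $w\in\Omega^+$, such that
\begin{equation}\label{mult}
d_A^{+*}w=t(\eta_1+\eta_2),\qquad t\Psi''-T_w\ge0
\end{equation}
on a subspace of $\ker d_A^+$ of codimension at most $m$.

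This holds even if $A$ is obstructed. Indeed, let $\theta:H^1_A\to H^2_A$ be the
Kuranishi map, and let $z_i\to0$ minimise $\Psi+|z|^4+i|\theta|^2$ locally. The
first and second order conditions at $z_i$ hold with the multiplier
$(1,-2i\theta(z_i))$, the second on $\ker d\theta(z_i)$. Normalise the multiplier
and pass to the limit. Gauge directions are null for the resulting form.

Write $w=w_0+t(w_1+w_2)$, where $w_0$ is low and $w_i=2\cG d_A^+\eta_i$ for
$i=1,2$. The kernel bound for $\cG$ gives
$$|w_1(y)|\lesssim\lambda(|x-y|+\lambda)^{-2}.$$
Sobolev's inequality gives $\|w_2\|_4\lesssim R$. The mean value inequality on
balls of radius $\lambda$ then gives $\|w_2\|_\infty=o(\lambda^{-1})$.

\emph{Step 3: transplanting harmonic forms.}
Consider any non-flat rescaled limit of $A$. Its scale is at least $c\lambda$,
because $|F|\lesssim\lambda^{-2}$. Take a finite-dimensional subspace of its space
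$\cH$, and let $\eps>0$. Cut off the elements near infinity and near the points
of concentration. For unit vectors, the error in $(d^*,d^+)$ can be made smaller
than $\eps$ in both $L^{4/3}$ and $L^2$.

Transplant the result to $X$, keeping its $L^2$ norm, and call it $\tilde a$. Put
$$b=\tilde a-2d_A^{+*}\cG d_A^+\tilde a .$$
Then $d_A^+b$ is the low part of $d_A^+\tilde a$. So $b\in\ker d_A^+$ after at
most $m$ linear conditions. Sobolev's inequality and the Weitzenb\"ock formula on
$1$-forms give
$$\|\tilde a\|_\lambda\lesssim1,\qquad\|b-\tilde a\|_\lambda\lesssim\eps .$$

\emph{Step 4: the low part is negligible.}
We claim that $t>0$ and $\lambda\|w_0\|_2=o(t)$. If not, we may normalise along a
subsequence so that $\|w_0\|_2=1$ and $t\lesssim\lambda$. Then
$\|d_Aw_0\|_2\lesssim t\to0$.

Apply Proposition \ref{rank} with $j=2m+2$, and then Lemma \ref{flat}(2). We
obtain $2m+2$ forms $\tilde a$ with disjoint supports away from $x$. On their
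span $T_{w_0}\ge c\|\cdot\|_2^2$, with $c$ independent of $\eps$. Some unit vector
in the span gives a form $b$ which lies in $\ker f'$ and in the subspace of
\eqref{mult}. By Steps 1 to 3,
$$t\big(|\Psi''(b)|+|T_{w_1+w_2}(b)|\big)\lesssim\eps+o(1),\qquad
T_{w_0}(b)\ge c-C\eps .$$
For small $\eps$ this contradicts \eqref{mult}.

\emph{Step 5: the limit at $x$.}
Now take $t=1$. Then $\lambda w$ is uniformly bounded. After rescaling it has a
weak limit $w_\infty\in L^\infty(\R^4)$. Let $a$ be a unit vector in the space
$\cH$ of $A_\infty$, and form $b$ as in Step 3. Since
$\|d_A^+\tilde a\|_1=O(\lambda)$ for fixed $\eps$, Step 4 gives
$$\Psi'(b)=\la w_0,d_A^+\tilde a\ra=o(1).$$
Letting $\eps\to0$, we find that $f_u'$ vanishes on $\cH$.

If $b\in\ker f'$, then
$$\lambda(\Psi''-T_w)(b)=-(c_0f_u''+T_{w_\infty})(a)+O(\eps)+o(1).$$
By \eqref{mult}, the positive index of $c_0f_u''+T_{w_\infty}$ on $\cH$ is at
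most $2m+1$. This contradicts Lemma \ref{flat}(3).
\end{proof}

\section{Torsion-free sheaves on non-K\"ahler surfaces}

In this section we prove Theorem \ref{equiv}. Fix $r$, $\delta$ and a Gauduchon
metric. Polystable bundles with determinant $\delta$ correspond to unitary
connections with fixed determinant whose trace-free part is an instanton
\cite{Bu1}. We call these connections instantons too.

Let $\overline M(c_2)$ be the compact space of ideal instantons $(\cE,Z)$, where
$Z$ is an effective $0$-cycle and $c_2(\cE)+\deg Z=c_2$. Passing to the gauge
group of $PU(r)$ divides the moduli space by a finite group, so
Theorem \ref{comp} applies.

\begin{prop}\label{merge}
For any two instantons $A_0,A_1$ there are cycles $Z_0,Z_1$ such that
$(A_0,Z_0)$ and $(A_1,Z_1)$ lie in one connected component of some
$\overline M(c_2)$.
\end{prop}

\begin{proof}
\emph{The model.}
The harmonic function $\sum_{i,\pm}|x\pm e_i|^{-2}$ on $\R^4$ has vanishing first
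and second derivatives at $0$. So the curvature of the associated 't~Hooft
$SU(2)$-instanton vanishes there. Move $0$ to infinity conformally and apply the
irreducible representation of dimension $r$. We obtain an $SU(r)$-instanton $B$
whose adjoint bundle has no parallel section, and $B=O(|x|^{-4})$ at infinity.

A bounded self-dual form $w$ with $d_Bw=0$ vanishes. Indeed,
$w=\text{const}+O(|x|^{-2})$. The boundary term of the Weitzenb\"ock formula is a
multiple of
$$\oint\sum\epsilon_{ijl}\la w_i,d_Bw_j\ra\wedge\omega_l ,$$
where the $\omega_l$ are the constant self-dual forms. Its leading term is exact,
and the rest tends to zero. So $w$ is parallel, hence zero.

\emph{Grafting.}
First let $A_0,A_1$ live on the same bundle, and let $A_t$ be the segment between
them. Choose a maximal $\delta_0$-separated set $x_1,\dots,x_n$ in $X$, with
$\delta_0$ small. Let $\lambda>0$ satisfy $b:=\lambda^{11/20}\le\delta_0/10$, and
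put $\tau=n\lambda^2$.

In a radial gauge at each $x_j$, replace $A_t$ on $B(x_j,b)$ by $B$ at scale
$\lambda$, and interpolate on $B(x_j,2b)$. Since $\lambda^3/b^5\le1$, this changes
$F^+$ by a bounded form. Its support has volume
$O(nb^4)=O(\tau\lambda^{1/5})$.

Let $\mu$ be the least eigenvalue of $L_+$ for the grafted connection. We claim
that for each $M\ge1$ there is $c>0$ such that
\begin{equation}\label{gap}
\mu\ge\min(M,c\tau)\qquad\text{for all small }\delta_0 .
\end{equation}
Otherwise there is a sequence with $\delta_0\to0$, $\mu\le M$ and $\mu=o(\tau)$.
Let $w$ be a unit eigenform. Then $w$ and $\nabla^*\nabla w$ are uniformly
bounded, and so is $\|\nabla w\|_2$. By averaging over $j$, there is an $x_j$ such
that the mean of $|w|$ on $B(x_j,\delta_0)$ is bounded below and
$$\int_{B(x_j,2\delta_0)}|\nabla w|^2=o(\delta_0^2),\qquad
\int_{B(x_j,\delta_0)}|d_Aw|^2=o(\lambda^2).$$
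At scale $\delta_0$, the form $w$ converges to a non-zero parallel form. At scale
$\lambda$ it converges to a bounded solution of $d_Bw=0$, hence to zero. This
contradicts Lemma \ref{neck} and proves \eqref{gap}.

\emph{Correction.}
Following \cite{T2}, use the norm
$$\|h\|_*=\sup_x\int\frac{|h(y)|}{|x-y|^2}\,dy+\frac{\|h\|_1}{\min(\mu,1)} .$$
For $\psi=L_+^{-1}h$ we have
\begin{equation}\label{taubes}
\|\psi\|_\infty\lesssim\|h\|_*,\qquad
\big\||d_A^{+*}\psi|^2\big\|_*\lesssim\|\psi\|_\infty\|h\|_* .
\end{equation}
For the first estimate, split $L_+^{-1}=\int_0^\infty e^{-sL_+}ds$ at $s=1$. For
the second, integrate the Bochner formula for $|\psi|^2$ against a scalar Green
function, and use $2\|d_A^{+*}\psi\|_2^2=\la h,\psi\ra$.

By \eqref{taubes} and the contraction principle, the equation
$F^+(A+2d_A^{+*}\psi)=0$ has a solution whenever
$\|F^+\|_*\|L_+^{-1}F^+\|_\infty$ is small. The solution $\psi$ is continuous,
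lies in $W^{1,2}$, and solves a diagonal elliptic system with quadratic gradient
term. So it is smooth, and it depends continuously on the parameters.

Let $\tau_1=M/c$. For $\tau=\tau_1$ and any $t$ we have $\|F^+\|_*\lesssim1$.
Splitting the heat integral at $M^{-1/2}$ gives
$\|L_+^{-1}F^+\|_\infty\lesssim M^{-1/2}$. For $t\in\{0,1\}$ the norm $\|F^+\|_*$
tends to zero with $\lambda$, uniformly for $0<\tau\le\tau_1$.

Choose $M$ large and then $\delta_0$ small. We obtain a path of instantons along
the three sides $t=0$, $\tau=\tau_1$ and $t=1$ of the parameter rectangle. As
$\tau\to0$ the correction tends to zero in $L^2$. So the ends of the path are
$(A_0,Z)$ and $(A_1,Z)$, with $Z$ supported on the $x_j$.

Finally suppose $c_2(A_1)-c_2(A_0)=e>0$. Modify the construction at $e$ of the
points. For $A_1$ graft nothing there, and for $A_0$ graft an instanton of charge
one at scale $\lambda^2$. The estimates for $t\in\{0,1\}$ are unchanged. They join
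$A_0$ and $A_1$, after adding points, to two instantons on the same bundle. Now
apply the previous case.
\end{proof}

\begin{lemma}\label{limit}
Suppose polystable bundles $\cE_n$ converge to $(\cE,Z)$. Then, for large $n$,
the bundle $\cE_n$ is equivalent to a subsheaf of $\cE$ of colength $\deg Z$.
\end{lemma}

\begin{proof}
It suffices to prove this along a subsequence. We use Buchdahl's theorem
\cite[Thm.\,1.3]{Bu2}, which says the following. Let stable bundles of fixed
topological type and bounded degree on a Gauduchon surface converge weakly to
$\cE$. Along a subsequence there are iterated blowups $X_n\to X$ which converge to
an iterated blowup $\pi:\tilde X\to X$. After complex gauge transformations, the
pulled back connections converge in $C^1$. The limit defines a holomorphic bundle
$\tilde\cE$ with $(\pi_*\tilde\cE)^{\vee\vee}=\cE$.

Assume first that the $\cE_n$ are stable. Their pullbacks occur in the Kuranishi
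family of $\tilde\cE$ relative to the family of iterated blowups. We may assume
that they lie on one irreducible component $T$ of its base. The bundles which are
pullbacks from $X$ are those which are trivial on the exceptional fibres. They
form a Zariski open subset $T^\circ\subset T$, which is therefore connected.

Take a disc $\mathbb D\to T$ through the origin whose other points lie in
$T^\circ$. Push the family down to $X\times\mathbb D$ and take its reflexive hull.
This is a flat family of torsion-free sheaves. The central fibre agrees with
$\cE$ off a finite set, so it is a subsheaf of $\cE$. Its colength is $\deg Z$ by
flatness.

In general, apply this to the stable summands of $\cE_n$ and take the direct sum.
Their topological types are constant along a subsequence, because the curvature
is bounded in $L^2$. In all these families the determinant stays near $\delta$.
It is made constant by twisting with an $r$-th root near $\cO_X$.
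\end{proof}

\begin{proof}[Proof of Theorem \ref{equiv}]
Let $C(c_2)$ be the set of equivalence classes. Taking the kernel of a length one
quotient at a locally free point defines a map $e:C(c_2)\to C(c_2+1)$. The
subsheaves of given finite colength in a bundle form a connected family
\cite{EL}. So each ideal instanton determines a class. By Lemma \ref{limit}, the
resulting map $\overline M(c_2)\to C(c_2)$ is locally constant.

This map is surjective. A torsion-free sheaf has a filtration with irreducible
quotients, and it deforms to their direct sum. Since $X$ is non-K\"ahler, the
degree maps $\operatorname{Pic}^0(X)$ onto $\R$. So we can twist the summands
continuously until they have equal slopes, keeping the determinant fixed. The
double dual is then polystable.

In particular $C(c_2)$ is finite. By Theorem \ref{comp}, for large $c_2$ every
connected component of $\overline M(c_2)$ contains a point with $Z\ne0$. So $e$ is
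surjective from some level on. By Proposition \ref{merge}, any two classes at
that level have the same image under a power of $e$. Hence $C(c_2)$ is a single
point for all large $c_2$.

Twisting by line bundles reduces $\delta$ to finitely many cases. So the bound on
$\Delta$ is independent of $\delta$.
\end{proof}

\section{Stable bundles on non-K\"ahler surfaces with $a(X)=0$}

It remains to pass from connectedness to irreducibility. Here $X$ is of class
VII. Thus $\chi(\cO_X)=0$, all plurigenera vanish, and the intersection form is
negative definite. Every torsion-free sheaf has $\Delta\ge0$ \cite{BL}.

Since $a(X)=0$, a torsion-free sheaf has at most as many independent sections as
its rank. By Serre duality, $\dim\Ext^2(\cF',\cF'')\le r^2$ for torsion-free
sheaves of rank at most $r$.

An irreducible sheaf $\cF$ is stable for every metric. It also satisfies
$\Ext^2(\cF,\cF)=0$. Indeed, a non-zero map $\cF\to\cF\otimes K_X$ would be
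injective, and its determinant would be a pluricanonical form. In rank $2$ this
argument appears in \cite{Ku}.

\begin{lemma}\label{local}
Let $\cF$ be torsion-free of rank $r$ with $\Delta$ large. Let $T$ be the base of
its versal deformation with fixed determinant \cite{ST}. Then $T$ is locally
irreducible and smooth in codimension one. The irreducible bundles form a dense
path-connected subset of every connected open set of $T$.
\end{lemma}

\begin{proof}
The space $T$ is defined by at most $r^2$ equations in a manifold. Let $n$ be the
dimension of this manifold. Suppose a member of the family fits into an exact
sequence
$$0\to\cF_1\to\cF_t\to\cF_2\to0$$
of torsion-free sheaves of positive rank. Put
$\xi=c_1(\cF_2)/r_2-c_1(\cF_1)/r_1$. Then
\begin{align*}
r\Delta&=r_1\Delta_1+r_2\Delta_2-\frac{r_1r_2}{2r}\,\xi^2,\\
-\chi(\cF_1,\cF_2)&=r_1r_2\Big(\Delta_1+\Delta_2-\frac12\xi(\xi-K_X)\Big).
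\end{align*}
By negative definiteness, $\dim\Ext^1(\cF_1,\cF_2)\ge c\Delta-C$. The natural map
$$\Ext^1(\cF_t,\cF_t)\to\Ext^1(\cF_1,\cF_2)$$
has a cokernel of dimension at most $2r^2$. It kills every deformation along
which $\cF_1$ deforms as a subsheaf.

Versality is an open condition. Hence each stratum of the relative Douady space
of such subsheaves maps to $T$ with rank at most $n-c\Delta+C$. There are
countably many strata. So the locus $\Sigma$ of sheaves which are not irreducible
is a countable union of manifolds of dimension at most $n-c\Delta+C$.

Outside $\Sigma$ the space $T$ is smooth. By Grothendieck's connectedness theorem
\cite{Gr}, a germ defined by $r^2$ equations in $\mathbb C^n$ cannot be
disconnected by removing an analytic subset of dimension less than $n-r^2-1$. So
$T$ is locally irreducible and smooth in codimension one for large $\Delta$.

For irreducible $\cF_t$ we also have $H^2(\mathcal End\,\cF_t^{\vee\vee})=0$. So
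local deformations of its singularities extend to global ones. These
singularities can be smoothed in rank at least two. By \cite{EL} it is enough to
smooth $\cO^{r-1}\oplus\mathcal I_x$, which is done by the Koszul extension.
Thus the sheaves which are not locally free form a proper analytic subset.

The regular locus of a connected open set of $T$ is a connected manifold.
Removing countably many submanifolds of real codimension at least two leaves it
dense and path-connected.
\end{proof}

\begin{proof}[Proof of Theorem \ref{irr} and Corollary \ref{filt}]
For large $\Delta$ there is a filtrable bundle with the given invariants
\cite{BL}. By Lemma \ref{local} there are irreducible bundles near every
torsion-free sheaf with these invariants. In particular
$\cM^{st}_{r,\delta,c_2}$ is non-empty.

By Theorem \ref{equiv}, any two irreducible bundles are joined by a path of
torsion-free sheaves. Cover this path by finitely many versal families. By
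Lemma \ref{local} and openness of versality, it can be replaced by a path of
irreducible bundles. So the irreducible bundles form a dense connected subset of
$\cM^{st}_{r,\delta,c_2}$, for any metric.

At these points the moduli space is smooth of dimension $2r^2\Delta$, by
Riemann--Roch. At any stable bundle $\cE$ it is defined by $h^2(\ad\cE)$ equations
in $H^1(\ad\cE)$, and $h^1-h^2=2r^2\Delta$. So it is a local complete
intersection. It is smooth in codimension one, hence normal. A connected normal
space is irreducible.

Finally, an arbitrary bundle and a filtrable bundle with the same invariants both
deform to irreducible bundles. These are joined by a path of bundles, which proves
the corollary.
\end{proof}

\begin{thebibliography}{Bu2}
\bibitem[BG]{BG} E. Ballico, E. Gasparim, \emph{On the meagerness of the set of
irregular bundles on Hopf surfaces}, arXiv:2604.25238.
\bibitem[BL]{BL} C. B\u anic\u a, J. Le Potier, \emph{Sur l'existence des fibr\'es
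vectoriels holomorphes sur les surfaces non-alg\'ebriques}, J. Reine Angew. Math.
378 (1987).
\bibitem[BH]{BH} P. Braam, J. Hurtubise, \emph{Instantons on Hopf surfaces and
monopoles on solid tori}, J. Reine Angew. Math. 400 (1989).
\bibitem[BM]{BM} V. Br\^\i nz\u anescu, R. Moraru, \emph{Stable bundles on
non-K\"ahler elliptic surfaces}, Comm. Math. Phys. 254 (2005).
\bibitem[Bu1]{Bu1} N. Buchdahl, \emph{Hermitian-Einstein connections and stable
vector bundles over compact complex surfaces}, Math. Ann. 280 (1988).
\bibitem[Bu2]{Bu2} N. Buchdahl, \emph{Sequences of stable bundles over compact
complex surfaces}, J. Geom. Anal. 9 (1999); arXiv:alg-geom/9505005.
\bibitem[CT]{CT} J. Cheeger, G. Tian, \emph{Curvature and injectivity radius
estimates for Einstein 4-manifolds}, J. Amer. Math. Soc. 19 (2006).
\bibitem[DK]{DK} S. Donaldson, P. Kronheimer, \emph{The geometry of
four-manifolds}, Oxford, 1990.
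\bibitem[EL]{EL} G. Ellingsrud, M. Lehn, \emph{Irreducibility of the punctual
quotient scheme of a surface}, Ark. Mat. 37 (1999).
\bibitem[GL]{GL} D. Gieseker, J. Li, \emph{Moduli of high rank vector bundles over
surfaces}, J. Amer. Math. Soc. 9 (1996).
\bibitem[Gr]{Gr} A. Grothendieck, SGA 2, Expos\'e XIII.
\bibitem[Ku]{Ku} M. K\"uhnel, \emph{Rigid holomorphic rank 2 vector bundles on
non-K\"ahler surfaces}, arXiv:1104.2489.
\bibitem[OG]{OG} K. O'Grady, \emph{Moduli of vector bundles on projective surfaces:
some basic results}, Invent. Math. 123 (1996).
\bibitem[OA]{OA} OpenAI, \emph{Global spherical shells on minimal surfaces of class
VII}, preprint, 2026.
\bibitem[Sch]{Sch} K. Sch\"obel, \emph{Moduli spaces of $PU(2)$-instantons on
minimal class VII surfaces with $b_2=1$}, arXiv:0705.3349.
\bibitem[ST]{ST} Y.-T. Siu, G. Trautmann, \emph{Deformations of coherent analytic
sheaves with compact supports}, Mem. Amer. Math. Soc. 238 (1981).
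\bibitem[T1]{T1} C. Taubes, \emph{Stability in Yang--Mills theories}, Comm. Math.
Phys. 91 (1983).
\bibitem[T2]{T2} C. Taubes, \emph{The stable topology of self-dual moduli spaces},
J. Differential Geom. 29 (1989).
\bibitem[Te]{Te} A. Teleman, \emph{Instantons and curves on class VII surfaces},
Ann. of Math. 172 (2010).
\end{thebibliography}

\end{document}
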